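# Unconditional uniqueness of BV solutions of isentropic gas flow, and convergence of the Godunov and Lax–Friedrichs schemes through shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the one-dimensional isentropic Euler equations for any $\gamma>1$, with or without quadratic pipe friction. We prove that solutions of small total variation are unique and stable among all bounded entropy solutions. The competing solution may be large and may contain vacuum, and no trace or regularity property is assumed. Hence, for small BV data, the solutions given by compensated compactness coincide with Glimm's solution, and the full Godunov and Lax–Friedrichs sequences converge to it.

## 1. Introduction

For a fixed value of the scaling parameter, the pipe flow model of Egger, Giesselmann, Kunkel and Philippi [EGKP] with a $\gamma$-law is
$$\rho_t+m_x=0,\qquad m_t+(\rho v^2+p(\rho))_x=-k\rho|v|v,\qquad m=\rho v. \tag{1}$$
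Here $k\ge0$ and $\gamma>1$. We put $\theta=(\gamma-1)/2$ and choose units so that $p=\theta^2\rho^\gamma/\gamma$. We also write (1) as $u_t+f(u)_x=G(u)$, where $u=(\rho,m)$.

The relative energy analysis of [EGKP] needs a smooth solution and leaves shocks aside. With shocks, a more basic question has remained open: do the classical schemes converge to a uniquely determined solution?

### Previous results

There are two existence theories.

* For data of small total variation there is Glimm's solution [Gl]. It belongs to a Lipschitz semigroup [Br] and is unique among entropy solutions of small variation [BG, BDL].
* For bounded data, compensated compactness gives bounded entropy solutions [DP, DCL, LPT, LPS]. They arise, for instance, as limits of *subsequences* of the Godunov and Lax–Friedrichs schemes [DCL].

No BV bound is known for these schemes, and for some $2\times2$ systems such bounds fail [BBJ]. Whether the two theories give the same solution is stated as an open problem in [Go].

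The strongest uniqueness theorem is due to Chen, Krupa and Vasseur [CKV, GKV], with a Hölder estimate by Chen, Faile and Krupa [CFK]. It uses only the energy inequality, but it assumes that the competing solution has the *Strong Trace Property*. This property is not known for solutions given by compensated compactness.

Weaker traces were obtained by Golding [Go] for $\gamma=3$, and by Talamini [Ta] for strictly hyperbolic, genuinely nonlinear $2\times2$ systems, which excludes vacuum. Krupa [Kr] records that it is unknown whether these traces suffice for the stability theory. He also shows that the trace hypothesis cannot be dropped for a certain non-convex pressure law when only the energy inequality is imposed.

### New results

Let $w=v+\rho^\theta$ and $z=v-\rho^\theta$ be the Riemann invariants, and let $\lambda_{1,2}=v\mp\theta\rho^\theta$. The set
$$\mathcal U_M=\{(\rho,m):\rho\ge0,\ |m|\le\rho(M-\rho^\theta)\}$$
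is compact and convex, and it contains the vacuum $(0,0)$.

Let $\omega$ be the probability measure on $(-1,1)$ proportional to $(1-y^2)^{(1-\theta)/(2\theta)}dy$. The *weak entropy pairs* are
$$\eta_g=\rho\int g(v+\rho^\theta y)\,d\omega,\qquad q_g=\rho\int(v+\theta\rho^\theta y)\,g(v+\rho^\theta y)\,d\omega .$$
As in [LPT, LPS], an *entropy solution* is a function with values in some $\mathcal U_M$ such that
$$\partial_t\eta_g(u)+\partial_xq_g(u)\le\nabla\eta_g(u)\cdot G(u)\qquad\text{for all convex }g\in C^2 .$$
The inequality is meant in distributions, and includes the initial datum $u_0$ when there is one. Affine $g$ give (1). We use the representative that is weakly continuous in time.

Fix $\bar u=(\bar\rho,0)$ with $\bar\rho>0$, and fix $M>\bar\rho^\theta$.

**Theorem 1.** *There are $\delta,T,C,\Lambda>0$, with $T=\infty$ if $k=0$, with the following property. Let $U_0\in\bar u+L^1(\mathbb R)$ satisfy $\mathrm{TV}(U_0)\le\delta$, and let $U$ be the BV semigroup solution of (1). Then every entropy solution $u$ with values in $\mathcal U_M$ satisfies, for all $R>0$ and $0\le t<T$,*
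$$\|u(t)-U(t)\|_{L^1(-R,R)}\le C\sqrt{R+t}\;\|u_0-U_0\|_{L^2(|x|\le R+2\Lambda t)} .$$

**Corollary 2.** *If $\|u_0-\bar u\|_\infty+\mathrm{TV}(u_0)$ is small enough, then (1) has exactly one entropy solution on $[0,T)$. For $k=0$ it is Glimm's solution, and by Galilean invariance $\bar u$ may be any non-vacuum state.*

**Corollary 3.** *For such data, the Godunov and Lax–Friedrichs schemes, as specified in Section 6, converge in $L^1_{\rm loc}([0,T)\times\mathbb R)$ to this solution. No subsequence is taken, and nothing is assumed about the variation or the minimum density of the numerical solution.*

We do not obtain a convergence rate or uniformity as $k\to\infty$, and we do not treat junctions. Corollary 3 does not cover the scheme of [EGKP], which discretizes the velocity equation rather than the momentum equation.

### Method

The framework of weights, shifts and front tracking comes from [LV, KV, CKV]. The comparison with the $L^1$ semigroup follows the idea of [CFK]. There are two main new ingredients.

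1. We do not construct shifts from a differential equation. If the contraction estimate failed, there would be a solution for which it fails at the largest possible rate. For that solution the best shift is a straight line of minimizers (Section 4).
2. Two explicit entropy pairs have a positive Jacobian on the whole state space, vacuum included, except at one point. This lets us exclude vacuum from a blow-up of the extremal solution (Section 3).

## 2. Preliminaries

Besides textbook facts on the Riemann problem and Glimm's interaction estimates [Br], we use two known theorems.

**(CC)** [DP, DCL, LPT, LPS]. Let $u_n$ take values in $\mathcal U_M$. Suppose that $\partial_t\eta_g(u_n)+\partial_xq_g(u_n)$ is precompact in $H^{-1}_{\rm loc}$ for every smooth $g$. Then $u_n$ is precompact in $L^1_{\rm loc}$.

**(BV)** [Br], [CG, Theorem 1.2]. For some $T>0$, with $T=\infty$ if $k=0$, system (1) generates a semigroup $\mathcal P_t$, $t<T$. Its domain contains all data in $\bar u+L^1$ of small variation. It is Lipschitz in $L^1$ with respect to time and data, and
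$$\|\mathcal P_hU-\mathcal S_hU-hG(U)\|_{L^1}=o(h).$$
Here $\mathcal S$ is the semigroup for $k=0$, which acts on piecewise constant data for short times by solving the Riemann problems.

As in [Br, Theorem 2.9], every piecewise Lipschitz curve $\psi$ of such data satisfies
$$\|\psi(t)-\mathcal P_t\psi(0)\|_{L^1}\le C\int_0^t\liminf_{h\downarrow0}\frac{\|\psi(t'+h)-\mathcal P_h\psi(t')\|_{L^1}}h\,dt'+C\sum_{t'\le t}\|\psi(t'+)-\psi(t'-)\|_{L^1}. \tag{2}$$

Let $(\eta,q)$ be the energy pair, given by $g=\xi^2/2$. Let $\mu\ge0$ be the energy dissipation measure of an entropy solution. The dissipation of $\eta_g$ satisfies $|\mu_g|\le\|g''\|_{L^\infty(-M,M)}\,\mu$. By Murat's lemma and (CC), entropy solutions with values in $\mathcal U_M$ and bounded $k$ form a compact set in $L^1_{\rm loc}$.

Put
$$\eta(u|\psi)=\eta(u)-\eta(\psi)-\nabla\eta(\psi)\cdot(u-\psi),\qquad q(u;\psi)=q(u)-q(\psi)-\nabla\eta(\psi)\cdot(f(u)-f(\psi)).$$
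Let $\bar c=\theta\bar\rho^\theta$. There is $\Lambda_0\ge2\bar c$ such that, for $u\in\mathcal U_M$ and $\psi$ near $\bar u$,
$$c|u-\psi|^2\le\eta(u|\psi)\le C|u-\psi|^2,\qquad |q(u;\psi)|\le\Lambda_0\,\eta(u|\psi). \tag{3}$$
Set $\Lambda=3\Lambda_0$.

In Sections 3 and 4, solutions take values in $\mathcal U_M$, and $k=0$ unless stated otherwise. Constants $c,C$ depend only on $\gamma,\bar\rho,M$.

## 3. Flows without dissipation

Call a solution *conservative* if $\mu=0$. It then conserves all weak entropies. For pairs $P_i=(\eta_i,q_i)$ write $[P_1,P_2]=\eta_1q_2-q_1\eta_2$. A *potential* of a conserved pair $P_1$ is a Lipschitz function $\Psi$ with $\Psi_x=\eta_1(u)$ and $\Psi_t=-q_1(u)$.

### 3.1 A positive Jacobian

In the pressure variable $y$, the measure $d\rho/\rho^2$ is $d\pi=\mathrm{const}\cdot y^{-b}dy$, where $b=1+1/\gamma\in(1,2)$. With $\bar p=p(\bar\rho)$, define
$$e=\int_{\bar p}^p y\,d\pi,\qquad I=\int_{\bar p}^p(y-\bar p)\,d\pi,\qquad S=\int_{\bar p}^p(p-y)y\,d\pi,$$
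and
$$A=\rho\Big(\frac{v^2}2+I\Big),\quad Q_A=vA+v(p-\bar p),\qquad J=\rho\Big(\frac{v^3}6+ve\Big),\quad Q_J=vJ+\frac{pv^2}2+S .$$
The pair $\mathbf A=(A,Q_A)$ is the energy pair relative to $\bar u$. Up to a constant in the flux, $\mathbf J=(J,Q_J)$ is the weak pair with $g=\xi^3/6-\mathrm{const}\cdot\xi$. Both pairs vanish to second order at $\bar u$. In particular, $|J|\le CA$ on $\mathcal U_M$.

**Lemma 4.** *$[\mathbf A,\mathbf J](u)>0$ for every $u\ne\bar u$, including the vacuum.*

*Proof.* At the vacuum the value is $\bar p\,S(0)>0$. For $\rho>0$ and $X=v^2/2$, expansion gives
$$\rho^{-1}[\mathbf A,\mathbf J]=\tfrac13(p+2\bar p)X^2-BX+IS,\qquad B=\int_{\bar p}^p\big((y-\bar p)^2+\bar p(p-\bar p)\big)d\pi .$$
This settles the case $p=\bar p$. Otherwise $I,S>0$, and it suffices to prove $B<2\sqrt{HS/3}$, where $H=(p+2\bar p)I$.

By homogeneity we may take $\bar p=1$ and $d\pi=y^{-b}dy$. The functions $S,H,B$ and their first derivatives vanish at $p=1$, and
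$$S''=p^{1-b},\qquad H''=p^{-1-b}\big((3-b)p^2-bp+2b\big),\qquad B''=p^{-b}\big((2-b)p+b\big).$$
Therefore
$$\tfrac43H''S''-(B'')^2=b\big(\tfrac83-b\big)\,p^{-2b}(p-1)^2 .$$
So for every $t>0$ the function $tS+H/(3t)-B$ is strictly convex, and hence positive for $p\ne1$. Minimizing over $t$ completes the proof. ∎

**Lemma 5.** *(a) A conservative solution in $\mathbb R^2$ that equals $\bar u$ on $\{x<\beta t\}$, with $\beta\le-\bar c$, equals $\bar u$ everywhere.*

*(b) For every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. Let $u$ be an entropy solution in $\mathbb R^2$ that equals a constant $u_-$ on $\{x<\beta t\}$ and has $\mu=\mu_0\delta_{x=\beta t}$, with $\mu_0$ constant. Suppose that*
$$|u_--\bar u|+\mu_0\le\varepsilon',\qquad-\Lambda\le\beta\le-\bar c+\varepsilon'.$$
*Then the mean of $|u-\bar u|$ on every square centred on the line is at most $\varepsilon$.*

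*Proof.* (a) Use the coordinates $(t,X)$ with $X=x-\beta t$, and normalize potentials to vanish for $X\le0$.

Suppose $\beta=-\bar c$. The potential $Z$ of $m-\bar c(\rho-\bar\rho)$ satisfies
$$-Z_t=\rho v^2+p-\bar p-\bar c^2(\rho-\bar\rho)\ge c|u-\bar u|^2\ge cZ_X^2 .$$
Hence $Z_t\pm\varepsilon Z_X\le C\varepsilon^2$ for every $\varepsilon>0$. Integrating along the lines of slope $\pm\varepsilon$ between $(t,X)$ and $\{X=0\}$ gives $|Z|\le C\varepsilon X$. Thus $Z=0$, and so $u=\bar u$.

Suppose $\beta<-\bar c$. Then $Q_A-\beta A\ge cA$ near $\bar u$. By Lemma 4, for large $N$ and some $c_1>0$,
$$Q_A-\beta A+N[\mathbf A,\mathbf J]\ge c_1A\quad\text{on }\mathcal U_M .$$
Choose $N'$ with $N|J|\le N'A$. Let $\Psi_A,\Psi_J$ be the potentials of $\mathbf A,\mathbf J$, and put $Z=-X+N\Psi_J-N'\Psi_A\le-X$. Then
$$\partial_t(Ae^Z)+\partial_X\big((Q_A-\beta A)e^Z\big)=-\big(Q_A-\beta A+N[\mathbf A,\mathbf J]\big)e^Z\le-c_1Ae^Z .$$
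The bounded nonnegative function $Y(t)=\int_0^\infty Ae^Z\,dX$ thus satisfies $Y'\le-c_1Y$ on all of $\mathbb R$. Hence $Y=0$.

(b) Rescale a sequence of counterexamples so that the square is the unit square centred at the origin. A limit in $L^1_{\rm loc}$ contradicts (a). ∎

### 3.2 Local entropies

Let $\mathcal N_r=\{|w-\bar w|\le r,\ |z-\bar z|\le r\}$. Fix a small $r_0$ such that $\mathcal N_{2r_0}$ lies in $\mathcal U_M$ and avoids the vacuum.

A *local pair* is a smooth solution $(\hat\eta,\hat q)$ of $\hat q_w=\lambda_2\hat\eta_w$, $\hat q_z=\lambda_1\hat\eta_z$ on $\mathcal N_{2r_0}$. For $\hat q-\lambda_2\hat\eta$ and $\hat q-\lambda_1\hat\eta$, this is a diagonal linear hyperbolic system. Integration along its characteristics gives, for every local pair $P$,
$$\sup_{\mathcal N_r}|P|\le C\sup_{\mathcal N_r\cap\{v=0\}}|P|\qquad(r\le2r_0). \tag{4}$$

**Lemma 6.** *Let $P_0(\rho)=(\eta_0,q_0)$ be smooth and supported in $\mathcal N_{2r_0}\cap\{v=0\}$. There is a weak pair $P$, with smooth $g$, that equals $P_0$ on $\{v=0\}$ and satisfies $\sup_{\mathcal U_M}|P|\le C\|P_0\|_{H^1}$.*

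*Proof.* In the variables $(\rho,v)$, entropy pairs satisfy
$$\hat\eta_{\rho\rho}=p'\rho^{-2}\hat\eta_{vv},\qquad(\hat q-v\hat\eta)_\rho=p'\rho^{-1}\hat\eta_v .$$
So we must prescribe $\hat\eta=\eta_0$ and $\hat\eta_v=\rho q_0'/p'$ at $v=0$.

The choices $g=\cos\zeta\xi$ and $g=\zeta^{-1}\sin\zeta\xi$ give the entropies $\rho\, j(\zeta\rho^\theta)\cos\zeta v$ and $\rho\, j(\zeta\rho^\theta)\zeta^{-1}\sin\zeta v$. Here $j$ is the normalized Bessel function of order $1/(2\theta)$. Hankel inversion represents the data as superpositions of these, with rapidly decaying coefficients. This gives a smooth $g$.

For each $v$, $\hat\eta$ has bounded support in $\rho$, by finite propagation. Also $\hat\eta_\rho\hat\eta_v=0$ at $\rho=0$. Hence $\int(\hat\eta_\rho^2+p'\rho^{-2}\hat\eta_v^2)\,d\rho$ is independent of $v$. Integrating $\hat\eta_\rho$ and $(\hat q-v\hat\eta)_\rho$ from $\rho=0$ and using Cauchy–Schwarz gives the bound. ∎

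By Lemma 6, a cutoff and (4), every local pair agrees on $\mathcal N_{r_0}$ with a weak pair. We call that weak pair its *extension*.

We use the kinetic pairs of Perthame and Tzavaras [PT]. Fix $z_0$ with $|z_0-\bar z|\le r_0$. For $|\xi-\bar w|\le2r_0$, let $(\Theta,\Xi)(\xi;\cdot)$ be the local pair solving the Goursat problem
$$\Xi=\lambda_2\Theta\ \text{ on }\{w=\xi\},\qquad(\Theta,\Xi)=(1,\lambda_2(\xi,z_0))\ \text{ on }\{z=z_0\}.$$
It depends smoothly on $\xi$. By continuity from $z=z_0$, for small $r_0$,
$$\Theta\ge\tfrac12,\qquad\Xi>0,\qquad\partial_\xi(\Xi/\Theta)\ge c .$$
For smooth, compactly supported $\phi$, differentiation shows that
$$P^+_\phi=\int_{\xi<w}\phi(\xi)(\Theta,\Xi)\,d\xi,\qquad P^-_\phi=\int_{\xi>w}\phi(\xi)(\Theta,\Xi)\,d\xi$$
are local pairs. If $\phi\ge0$, symmetrization gives
$$\big[P^\pm_\phi,P^\pm_{(\xi-\bar w)\phi}\big]\ge c\iint\phi(\xi)\phi(\xi')(\xi-\xi')^2\,d\xi\,d\xi', \tag{5}$$
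with the same range of integration in each variable. The same construction applies to $z$ and $\lambda_1$, apart from the sign of $\Xi$.

### 3.3 Exclusion of vacuum

The next lemma uses a De Giorgi iteration, as [Go] does for $\gamma=3$.

**Lemma 7.** *There is $\varepsilon_0>0$ with the following property. If $u$ is conservative in a square and the mean of $|u-\bar u|$ there is at most $\varepsilon_0$, then $u\in\mathcal N_{r_0}$ a.e. in the concentric square of half the size.*

*Proof. Step 1: Jacobians that are positive locally.* Let $0<r'<r''\le r_0$ and $\Delta=r''-r'$. Rescale a fixed nonnegative bump to a function $\phi$ of integral one supported in $(\bar w+r',\bar w+r'')$. Form the Jacobian (5) of the extensions of $P^+_\phi$ and $P^+_{(\xi-\bar w)\phi}$. Do the same on the other three sides of $\mathcal N_{r'}$, and let $D_{r',r''}$ be the sum of the four Jacobians.

All these pairs vanish on $\mathcal N_{r'}$. By Lemma 6, the two pairs in each Jacobian are bounded on $\mathcal U_M$ by $C\Delta^{-1/2}$ and $Cr''\Delta^{-1/2}$. Thus
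$$D_{r',r''}\ge c\Delta^2\,\mathbf 1_{u\notin\mathcal N_{r''}}\ \text{ on }\mathcal N_{r_0},\qquad|D_{r',r''}|\le Cr''/\Delta\ \text{ on }\mathcal U_M. \tag{6}$$

*Step 2: a sum of Jacobians that is nonnegative globally.* For small $r$, multiply the values of $\mathbf A$ and $\mathbf J$ on $\{v=0\}$ by a cutoff equal to one on $\mathcal N_{2r}$ and supported in $\mathcal N_{3r}$. Lemma 6 gives weak pairs $\mathbf A_r,\mathbf J_r$ of size $O(r^{3/2})$ on $\mathcal U_M$. By (4), they are $O(r^2)$ on $\mathcal N_{r_0}$ and equal $\mathbf A,\mathbf J$ on $\mathcal N_{2r}$.

Let $D'=[\mathbf A-\mathbf A_r,\mathbf J-\mathbf J_r]$. It vanishes on $\mathcal N_{2r}$. By Lemma 4, $D'\ge c_0>0$ outside $\mathcal N_{r_0}$ for all small $r$. On $\mathcal N_{r_0}\setminus\mathcal N_{2r}$, again by Lemma 4,
$$D'\ge[\mathbf A,\mathbf J]-Cr^2|u-\bar u|^2\ge-o(r^2).$$
By (6) we can choose $t>0$, independent of $r$, such that $t|D_{r,2r}|\le c_0/2$. Now fix $r$ small enough. Then $D^*=D'+tD_{r,2r}$ is nonnegative on $\mathcal U_M$ and has a positive lower bound outside $\mathcal N_{2r}$. All the pairs in $D^*$ vanish on $\mathcal N_r$.

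*Step 3: iteration.* For $n\ge1$ put $r_n=r(1-2^{-n})$. With a large $C$,
$$D_n:=D_{r_n,r_{n+1}}+C2^nD^*\ge c\,4^{-n}\mathbf 1_{u\notin\mathcal N_{r_{n+1}}}\quad\text{on }\mathcal U_M .$$
Rescale to the unit square. Let $Q_n$ be the concentric square of side $\frac12+2^{-n}$, and let $a_n=|Q_n\cap\{u\notin\mathcal N_{r_n}\}|$. Let $\chi$ be a cutoff between $Q_{n+1}$ and $Q_n$.

Consider a term $[P,P']$ of $D_n$, and let $\Psi$ be the potential of $P$ with mean zero on $Q_n$. Then $[P,P'](u)=\operatorname{div}_{t,x}(\Psi P'(u))$. The Sobolev–Poincaré inequality gives
$$\Big|\iint\chi\,[P,P'](u)\Big|\le C2^n\|\Psi\|_{L^2}\|P'(u)\|_{L^2}\le C2^n\|P(u)\|_{L^1}\|P'(u)\|_{L^2}\le C^na_n^{3/2}.$$
Hence $a_{n+1}\le C^na_n^{3/2}$. Since $a_1\le C\varepsilon_0$, we get $a_n\to0$ if $\varepsilon_0$ is small. ∎

### 3.4 Constant traces

A conservative solution in the half-plane $H=\{\pm(x-\beta t)>0\}$ has *constant traces* if, for each weak pair $P=(\hat\eta,\hat q)$ with smooth $g$, there is a number $\alpha(P)$ such that
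$$\partial_t(\hat\eta(u)\mathbf 1_H)+\partial_x(\hat q(u)\mathbf 1_H)=\pm\alpha(P)\,\delta_{x=\beta t}. \tag{7}$$
The next lemma is a form of Talamini's half-space Liouville theorem [Ta]. We give a short proof.

**Lemma 8.** *Suppose also that $\beta<0$ and $u\in\mathcal N_{r_0}$ a.e. Let $\nu$ be a probability measure on $\mathcal N_{r_0}$ such that $\langle\nu,\hat q-\beta\hat\eta\rangle=\alpha(P)$ for all $P$. Then $\nu$ is a Dirac mass.*

*Proof.* By extension, the hypotheses hold for all local pairs. We claim that if $P_1,P_2$ have disjoint supports, then their traces satisfy $\alpha_1\alpha_2=0$.

Suppose not. Their potentials can be normalized so that $\Psi_i=-\alpha_it$ on $\partial H$. Then $W=\alpha_2\Psi_1-\alpha_1\Psi_2$ vanishes on $\partial H$, and $P_1(u)\cdot\nabla_{t,x}W=0$ a.e. Test (7) for $P_1$ with $\chi\,(1-n|W|)_+$ and let $n\to\infty$. This gives
$$\iint_{H\cap\{W=0\}}P_1(u)\cdot\nabla\chi=\mp\alpha_1\int\chi(t,\beta t)\,dt .$$
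Almost everywhere on $\{W=0\}$ we have $\nabla W=0$, that is, $\alpha_2P_1(u)=\alpha_1P_2(u)$. Since the supports are disjoint, $P_1(u)=0$ there. So $\alpha_1=0$, a contradiction.

Suppose that $\nu$ charges both $\{w>\xi_0\}$ and $\{w<\xi_0\}$. Since $\Xi-\beta\Theta>0$, there are pairs $P^+_{\phi_1}$ and $P^-_{\phi_2}$, supported in these two sets, with positive traces. This contradicts the claim. Hence $\nu$ is carried by a line $\{w=w_0\}$.

Now use the kinetic pairs for $z$, normalized on this line. Their traces are
$$\int\phi(\xi)\,(\lambda_1(w_0,\xi)-\beta)\,\nu(\{\pm(z-\xi)>0\})\,d\xi .$$
The factor $\lambda_1(w_0,\xi)-\beta$ has at most one zero. The same argument therefore shows that $z$ is constant $\nu$-a.e. ∎

## 4. Contraction at a shock without a trace hypothesis

Let $(u_L,u_R)$ be an admissible 1-shock with speed $\sigma$. Let $e_1,e_2$ be right eigenvectors of $f'(u_L)$, orthonormal for $\nabla^2\eta(u_L)$, with $\Gamma:=\nabla\lambda_1\cdot e_1>0$. Let $l_1,l_2$ be the dual basis, and put $s=-l_1\cdot(u_R-u_L)>0$. For a large parameter $K$, assume that
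$$|u_L-\bar u|+s\le K^{-4}. \tag{8}$$
Write $\eta_L=\eta(\cdot|u_L)$ and $q_L=q(\cdot\,;u_L)$, and similarly for $u_R$. Define
$$\tilde\eta=(1+Ks)\eta_L-\eta_R,\qquad\tilde q=(1+Ks)q_L-q_R,$$
$$L(\beta)=K^{-1}(\beta-\sigma)^2+(-2\Lambda_0-\beta)_+^2,\qquad\mathcal I=[-\Lambda,-\bar c/2].$$

Let $u$ be an entropy solution in a rectangle, and let $\bar\mu$ be the time marginal of its dissipation there. Call $(u,\Phi)$ *admissible* if $\Phi$ is bounded and
$$\Phi_x=\tilde\eta(u),\qquad\Phi_t+\tilde q(u)\le-\bar\mu(dt)\otimes dx. \tag{9}$$
The model example is $\Phi(t,x)=(1+Ks)\int_{-\infty}^x\eta_L(u)+\int_x^\infty\eta_R(u)$.

By (9), $\Phi$ is Lipschitz in $x$ and $\Phi_t$ is bounded above. So the limits $\Phi(t+,x)\le\Phi(t-,x)$ exist everywhere. On $\Omega=(0,1)\times(-2\Lambda,2\Lambda)$ define
$$\operatorname{val}\Phi=\min_{\beta\in\mathcal I}\big\{\Phi(1-,\beta)+sL(\beta)\big\}-\Phi(0+,0).$$

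**Proposition 9.** *There is $K_0$ such that, if $K\ge K_0$ and (8) holds, then $\operatorname{val}\Phi\le0$ for every admissible $(u,\Phi)$ on $\Omega$.*

### 4.1 An algebraic inequality

We need a variant of the small-shock estimate of [GKV]. In this subsection only, $x$ and $y$ are coordinates in state space. Put
$$h=\tilde\eta/s,\qquad F=-(\tilde q-\sigma\tilde\eta)/s,\qquad b=\beta-\sigma,\qquad\mathcal R=F+bh+L(\beta),\qquad h_*=-L'(\beta).$$

**Lemma 10.** *Fix $C_0$ and let $K$ be large. Let $\beta\in\mathcal I$, and suppose that*
$$\beta\ge-2\Lambda_0-C_0/K,\qquad|u_--u_L|\le C_0/K,\qquad h(u_-)\le h_* .$$

*(a) If $b\ge K^{-1/2}$, then $\mathcal R(u_-)\le0$.*

*(b) Suppose that $h(u_+)\ge h_*$ and $|u_+-u_-|\le C_0/K$. Suppose also that either $u_+=u_-$, or $(u_-,u_+)$ is an admissible 1-shock of speed $\beta$. Let $\mu_0$ be the energy dissipation rate of this jump. Then $\mathcal R(u_-)\le\mu_0/s$.*

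*Proof.* Constants may depend on $C_0$. Write $\xi=u-u_L=xe_1+ye_2$ and $X=x+s/2$, and let $|\xi|\le C/K$.

Lax's expansions give
$$u_R-u_L=-se_1+O(s^2),\qquad\sigma=\lambda_1(u_L)-\Gamma s/2+O(s^2).$$
The shock dissipates energy at the rate $d_0=\Gamma s^3/12+O(s^4)$. Put $l=(\nabla\eta(u_L)-\nabla\eta(u_R))/s=l_1+O(s)$. Then, exactly,
$$h=K\eta_L-l\cdot\xi-\eta_R(u_L)/s,\qquad F=l\cdot(f(u)-f(u_L)-\sigma\xi)+d_0/s-K(q_L-\sigma\eta_L).$$
Taylor expansion gives
$$l\cdot(f(u)-f(u_L)-\sigma\xi)=\tfrac\Gamma2(x^2+sx)+O\big((|x|+s)|y|+y^2+(x^2+s^2)/K\big),$$
$$q_L-\sigma\eta_L=\tfrac12(\lambda_2(u_L)-\sigma)y^2+\tfrac\Gamma3x^3+O(sx^2+|\xi|^2|y|+x^4).$$
Using Young's inequality and (8), we obtain
$$h=-X(1-Kx/2)+O\big(Ky^2+(|X|+s)/K\big),$$
$$F\le\tfrac\Gamma2X^2\big(1-\tfrac23Kx\big)-\tfrac\Gamma{24}s^2-cKy^2+C(X^2+s^2)/K .$$
If $Kx\ge7/4$, the first term in the last line is at most $-\Gamma X^2/12$. Otherwise the formula for $h$ gives $X^2\le C(h^2+y^2+s^2/K^2)$. In both cases,
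$$F\le-\tfrac\Gamma{24}s^2+Cs^2/K-c(X^2+Ky^2)+Ch^2. \tag{10}$$

(a) Here $L=b^2/K$ and $-C/K\le h(u_-)\le-2b/K$. By (10), $F(u_-)\le b|h(u_-)|/2$. Hence $\mathcal R(u_-)\le b\,h(u_-)/2+b^2/K\le0$.

(b) Let $\epsilon=(-2\Lambda_0-\beta)_+\le C_0/K$. If $\epsilon>0$, then $b\le-\Lambda_0$. Therefore
$$L+bh_*=-b^2/K+\epsilon^2+2\epsilon b\le-cKh_*^2 .$$
Choose $t\in[0,1]$ such that $u_*=u_-+t(u_+-u_-)$ has $h(u_*)=h_*$. By (10),
$$\mathcal R(u_*)\le-\tfrac\Gamma{24}s^2+Cs^2/K-c(X_*^2+Ky_*^2). \tag{11}$$
This settles the case $u_+=u_-$.

Otherwise $u_+-u_-=-\tau(e_1+O(1/K))$ with $\tau>0$, and $\mu_0=\frac\Gamma{12}\tau^3(1+O(1/K))$. We have
$$\nabla\mathcal R=-\nabla h\cdot(f'-\beta),\qquad-\nabla h=l_1+O(s+K|\xi|),\qquad\nabla^2h=O(K).$$
The function $f(u)-\beta u$ takes the same value at $u_-$ and $u_+$. Expanding it along the segment gives
$$\mathcal R(u_-)-\mathcal R(u_*)=\tfrac\Gamma2t(1-t)\tau^2+O\big(\tau^2(K^{-1}+K|\xi_*|+K\tau)\big). \tag{12}$$

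Suppose that $\mathcal R(u_-)>\mu_0/s$. The right side of (12) is $O(\tau^2)$. So (11) gives first $\tau\le Cs$, and then $|\xi_*|\le Cs$. The error in (12) is therefore $O(s^2/K)$, and
$$0<\mathcal R(u_-)-\frac{\mu_0}s\le-c(X_*^2+Ky_*^2)-\frac{\Gamma(\tau-s)^2(2\tau+s)}{24s}-\frac\Gamma2\tau^2\Big(t-\frac12\Big)^2+\frac{Cs^2}K .$$
It follows that
$$n:=|u_--u_L|+|u_+-u_R|\le Cs/\sqrt K .$$
Also $|b|\le Cn$, because the shock speed is an eigenvalue of the mean of $f'$ along the segment joining the two states.

Let $(x_-,y_-)$ be the coordinates of $u_--u_L$. Let $(x_+,y_+)$ be those of $u_+-u_R$ in the corresponding basis at $u_R$. Subtracting the two Rankine–Hugoniot conditions gives
$$(f'(u_R)-\beta)(u_+-u_R)-(f'(u_L)-\beta)(u_--u_L)=O(sn).$$
Hence $y_+=y_-+O(sn)$. Moreover $\lambda_1(u_L)-\beta\ge cs$ and $\lambda_1(u_R)-\beta\le-cs$. Thus
$$\begin{aligned}s\mathcal R(u_-)-\mu_0&=(q_R-\beta\eta_R)(u_+)-(1+Ks)(q_L-\beta\eta_L)(u_-)+sL(\beta)\\&\le-cs(x_-^2+x_+^2+Ky_-^2)+Cs|y_-|n+Csn^2/\sqrt K .\end{aligned}$$
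Since $n^2\le C(x_-^2+x_+^2+y_-^2)$, the right side is nonpositive for large $K$. This is a contradiction. ∎

### 4.2 Proof of Proposition 9

Let $s\vartheta$ be the supremum of $\operatorname{val}\Phi$ over all admissible pairs on $\Omega$. It is finite by (9). Suppose that $\vartheta>0$.

**Step 1: the supremum is attained.** Take a maximizing sequence with $\Phi_n(0+,0)=0$. By (9), for every $\beta\in\mathcal I$,
$$\operatorname{val}\Phi_n-sL(\beta)-C(1-t+|x-\beta|)\le\Phi_n(t,x)\le C(t+|x|).$$
So $\Phi_n$ is bounded in $L^\infty$, and then in BV by (9). Along a subsequence, $(u_n,\Phi_n)$ converges a.e. to a pair $(u,\Phi)$. The dissipation measures converge weakly, so (9) holds in the limit. The displayed bounds give $\operatorname{val}\Phi=s\vartheta$. Normalize $\Phi(0+,0)=0$.

**Step 2: a straight line of minimizers.** Admissibility is preserved by restriction, by translation, and by the scaling $(u,\Phi)\mapsto(u(r\,\cdot),\Phi(r\,\cdot)/r)$. So whenever $x\in t\mathcal I$ and $0<r\le1-t$, there is $\beta'\in\mathcal I$ with
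$$\Phi((t+r)-,x+r\beta')-\Phi(t+,x)+rsL(\beta')\le rs\vartheta. \tag{13}$$
For $0<t<1$ and $x\in t\mathcal I$, define
$$\mathcal G(t,x)=\Phi(t+,x)+st\,L(x/t)-s\vartheta t .$$
Apply (13) with $r=1-t$. The convexity of $L$ gives $\operatorname{val}\Phi\le\mathcal G(t,x)+s\vartheta$. Hence $\mathcal G\ge0$.

Next apply (13) $n$ times with $r=1/n$, starting at the origin. Let $\beta_1,\dots,\beta_n$ be the slopes obtained, and let $\beta^{(n)}$ be their mean. Then
$$\Phi(1-,\beta^{(n)})+\frac sn\sum_jL(\beta_j)\le s\vartheta\le\Phi(1-,\beta^{(n)})+sL(\beta^{(n)}).$$
Since $L$ is strictly convex, all the slopes equal $\beta^{(n)}$. Summing (13) over the first steps then gives $\mathcal G(t,\beta^{(n)}t)\le C/n$ for all $t$. For a limit point $\beta$ of $\beta^{(n)}$ we conclude that
$$\mathcal G\ge0,\qquad\mathcal G(t,\beta t)=0\quad(0<t<1). \tag{14}$$

**Step 3: blow-up.** We blow up as in [Va]. For each weak pair $P$, the field $P(u)$ is bounded and its divergence is a measure. It therefore has bounded weak normal traces $\alpha^\pm(P)(t)$ on the two sides of $x=\beta t$. The restriction of $\mu$ to this line is $\mu_0(t)\,dt$, where $\mu_0=\alpha^-(\eta,q)-\alpha^+(\eta,q)\ge0$.

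Average (9) over a thin strip on either side of the line, and let its width tend to zero. By (14), for a.e. $t$,
$$s\vartheta-sL(\beta)\le-\alpha^\pm(\tilde\eta,\tilde q)(t)-\mu_0(t). \tag{15}$$

Choose $t_0\in(0,1)$ at which (15) holds and such that:

* $t_0$ is a Lebesgue point of the traces, for a countable dense family of $g$ containing $1,\xi,\xi^2/2$;
* the part of $\mu$ off the line gives mass $o(r)$ to the ball of radius $r$ about $(t_0,\beta t_0)$.

Almost every $t_0$ has these properties. Blow up at this point and pass to a limit in $L^1_{\rm loc}$. The limit, again called $u$, is an entropy solution in $\mathbb R^2$. It is conservative in both half-planes and has constant traces $\alpha^\pm(\cdot)(t_0)$. By density, (7) holds for every smooth $g$. Write $\mu_0=\mu_0(t_0)$.

The minimality in (14) passes to the blow-up. For a.e. $t$ and all $d>0$,
$$\frac1d\int_{\beta t-d}^{\beta t}h(u)\,dx\le h_*\ \ \text{if }\beta>-\Lambda,\qquad\frac1d\int_{\beta t}^{\beta t+d}h(u)\,dx\ge h_*\ \ \text{if }\beta<-\bar c/2. \tag{16}$$

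Let $\nu_\pm$ be a limit, as $n\to\infty$, of the distribution of the values of $u$ on $\{|t|<n,\ 0<\pm(x-\beta t)<1\}$. Integrating (7) shows that $\langle\nu_\pm,\hat q-\beta\hat\eta\rangle=\alpha^\pm(P)$. So (15) becomes
$$0<\vartheta\le\langle\nu_\pm,\mathcal R\rangle-\mu_0/s. \tag{17}$$

**Step 4: the speed.** By (3) and Young's inequality, on all of $\mathcal U_M$,
$$h\ge\tfrac9{10}K\eta_L-\frac CK,\qquad\frac{|\tilde q|}s\le\tfrac{11}{10}\Lambda_0K\eta_L+\frac CK\le\tfrac32\Lambda_0h+\frac CK. \tag{18}$$
Suppose that $\beta=-2\Lambda_0-\epsilon$ with $\epsilon\ge0$. By (16), $\langle\nu_+,h\rangle\ge h_*\ge2\epsilon$. Then (17) and (18) give
$$0<C/K+\epsilon^2-2\epsilon\,(\Lambda_0/2+\epsilon).$$
Hence $\epsilon\le C/K$. In all cases, therefore, $\beta\ge-2\Lambda_0-C/K>-\Lambda$ and $|h_*|\le C/K$.

**Step 5: the left side.** By (16) and (18), the mean of $|u-u_L|^2$ on every interval $(\beta t-d,\beta t)$ is at most $C/K^2$.

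Each point of the left half-plane is the centre of a square inside that half-plane, of size comparable to its distance from the line. For large $K$, Lemma 7 applies to these squares. Thus $u\in\mathcal N_{r_0}$ on the left. By Lemma 8, $\nu_-=\delta_{u_-}$, where $|u_--u_L|\le C/K$ and $h(u_-)\le h_*$.

Lemma 10(a) and (17) now force $\beta<\sigma+K^{-1/2}$. Also, (17) gives $\mu_0\le Cs$.

**Step 6: the right side.** Replace $u$ by the constant $u_-$ on the left half-plane. This changes no trace, so the result is an entropy solution with dissipation $\mu_0\delta_{x=\beta t}$.

For large $K$, Lemma 5(b) applies. Lemma 7 then gives $u\in\mathcal N_{r_0}$ on the right as well. By Lemma 8 and (16), $\nu_+=\delta_{u_+}$ with $h(u_+)\ge h_*$.

The traces of mass and momentum agree on the two sides. So $(u_-,u_+,\beta)$ satisfies the Rankine–Hugoniot conditions, with dissipation $\mu_0\ge0$. Both states lie in $\mathcal N_{r_0}$ and $\beta<0$. Since $r_0$ is small, either $u_+=u_-$ or the jump is an admissible 1-shock. In either case
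$$|u_+-u_-|\le C\mu_0^{1/3}\le C/K .$$
Lemma 10(b) now contradicts (17). ∎

**Corollary 11.** *Given $K_1\ge K_0$ and $\varepsilon>0$, there is $\varepsilon'>0$ with the following property. Suppose that $K\in[K_0,K_1]$, that (8) holds, that the friction coefficient is at most $\varepsilon'$, and that the inequality in (9) holds up to an error $\varepsilon'$. Then $\operatorname{val}\Phi\le\varepsilon$.*

*Proof.* Take a sequence of counterexamples with $\varepsilon'\to0$. The choice $\beta=\sigma$ shows that $\operatorname{val}\Phi\le CK_1s+\varepsilon'$, so $s$ stays away from zero. The compactness argument of Step 1 then produces a counterexample to Proposition 9. ∎

The corresponding statements for 2-shocks follow from the reflection $(x,v)\mapsto(-x,-v)$.

## 5. Proof of Theorem 1

Constants may now also depend on $k$ and $K_0$. If $k>0$, we take $T\le1$. Fix $t_1<T$ and $R$, and put $I(t)=\{|x|\le R+2\Lambda(t_1-t)\}$.

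We construct a front tracking function $\psi$ whose shocks are moved according to Corollary 11. It depends on four small parameters $\varepsilon,\tau,\varepsilon_1,d$. We write $o(1)$ for a quantity that vanishes when we let $d\to0$, then $\varepsilon_1\to0$, then $\tau\to0$, and finally $\varepsilon\to0$.

### 5.1 Configurations and weights

A *configuration* is a finite ordered list of fronts. Each front has a position $x_\alpha$, a family, and a strength $s_\alpha\neq0$. The strength is the jump of $z$ for the first family and of $w$ for the second, and it is negative for shocks.

Starting from $\bar u$ on the left and following the wave curves, we obtain a piecewise constant function $\psi^0$. We reset $\psi^0=\bar u$ to the right of a fixed point $R_1$, chosen beyond $I(0)$ and beyond the reach of all fronts. The jump at $R_1$ does not count as a front.

Two fronts *approach* if a 2-front lies to the left of a 1-front, or if they belong to the same family and at least one is a shock. Let $V=\sum|s_\alpha|$, and let $Q=\sum|s_\alpha s_{\alpha'}|$, summed over approaching pairs. Define the weight
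$$a(x)=\exp\Big(K'\Big[\sum_{\text{1-shocks},\ x_\alpha>x}|s_\alpha|+\sum_{\text{2-shocks},\ x_\alpha<x}|s_\alpha|+C_*Q\Big]\Big),$$
where $C_*$ is a large constant.

We will have $V\le C\delta$ throughout. Choose $K'$ large, and then $\delta$ small. Then $1\le a\le2$. At each shock, the ratio of the two weights is $1+Ks$, with $K$ in a fixed interval $[K_0,K_1]$, and (8) holds.

Let $\mathcal F_t$ be the friction flow, which fixes $\rho$ and sends $v$ to $v/(1+kt|v|)$. For $j\tau\le t<(j+1)\tau$ put
$$\psi(t)=\mathcal F_{t-j\tau}(\psi^0(t)).$$
By Galilean invariance, each front of $\psi$ becomes an exact wave of the same strength after its right state is changed by $O(\tau|s_\alpha|)$. For a shock, let $\sigma_\alpha$ be the speed of that exact wave.

### 5.2 The algorithm

Start from a piecewise constant function that equals $\bar u$ outside a compact set, has variation at most $C\delta$, and is within $\varepsilon$ of $U_0$ in $L^1$. Resolve its jumps into waves. There are two kinds of *events*.

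* **Collision.** If two adjacent fronts of strengths $s',s''$ are less than $d$ apart, replace them by the waves of the Riemann problem for their outer states. If they have the same family and $|s's''|\le\varepsilon_1$, discard the outgoing wave of the other family. All other strengths are kept, and the states to the right are recomputed.
* **Restart** (only if $k>0$). At the times $j\tau$, replace $\psi^0$ by $\psi(j\tau-)$ and resolve each front into waves.

Initially and after each event, we do two things. We split every rarefaction of strength $s_\alpha>2\varepsilon$ into $\lceil s_\alpha/\varepsilon\rceil$ equal pieces. We then move the fronts, keeping their order, so that all gaps are at least $2d$. No front needs to move further than $2d$ times the number of fronts.

When all gaps are at least $d$, we make a **transport step** of duration $r=d/(10\Lambda)$. The step is shortened if necessary to end at a restart time or at $t_1$. A rarefaction moves with the characteristic speed of its right state in $\psi^0$. A 1-shock moves with a speed $\beta_\alpha\in\mathcal I$, and a 2-shock with a speed $\beta_\alpha\in-\mathcal I$. These speeds are chosen in Section 5.3.

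Gaps between adjacent fronts that do not approach never decrease in a transport step. Hence only approaching fronts collide.

*Bounds.* By Glimm's estimates, a collision changes the signed strength of each family by $O(|s's''|)$ and decreases $Q$ by at least $|s's''|/2$. Thus $V+C_*Q$ does not increase. Neither does $a$, outside the small set swept by the fronts that are replaced or moved.

A restart changes the waves at each front by $O(\tau|s_\alpha|)$. It therefore multiplies $V+C_*Q$ by at most $e^{C\tau}$, and the same holds for $a$ outside the swept set. Consequently $V\le C\delta$, and $\sum|s's''|\le C$, summed over all collisions.

*Counting.* Consider $\sum(s_\alpha-\varepsilon)_+$. Splitting a front lowers it by at least $s_\alpha/2$, and a collision raises it by at most $C|s's''|$. So at most $C/\varepsilon$ fronts are added between two restarts. The initial number of fronts, plus all later increases, is thus bounded by a number $N$ independent of $\varepsilon_1$ and $d$.

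The collisions are bounded as follows.

* There are at most $N$ discarding collisions, since each removes a front.
* There are at most $C/\varepsilon_1$ other collisions within one family.
* Between these events, splittings and restarts, there are at most $N^2$ crossings of the two families.

The total number of events is therefore bounded independently of $d$.

The discarded waves have total strength $O(N\varepsilon_1)$. It follows that the jump at $R_1$ is $o(1)$, and so is the sum of the $L^1$ changes of $\psi$ over all events.

### 5.3 The relative energy

Define
$$E(t)=\int_{I(t)}a\,\eta(u|\psi)\,dx .$$
Here $\eta(u)(t)$ means the weak right limit in time, which exists by the energy inequality. It is at least $\eta(u(t))$ by convexity, and at $t=0$ it is at most $\eta(u_0)$.

By Section 5.2, each restart multiplies $E$ by at most $e^{C\tau}$. Apart from this, all events together increase $E$ by $o(1)$.

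Consider a transport step starting at time $t_0$. If some front is within distance $d$ of $\partial I(t_0)$, we move all shocks with the speeds $\sigma_\alpha$. Then $E$ increases by $O(Nr)$. The boundary moves with speed $2\Lambda$, so the number of such steps is bounded independently of $d$. They contribute $o(1)$ in total.

In every other step, shocks outside $I(t_0)$ move with the speeds $\sigma_\alpha$. For the fronts inside, freeze $a$ and $\psi$ at time $t_0$. Away from the fronts,
$$\partial_t\big(a\eta(u|\psi)\big)+\partial_x\big(aq(u;\psi)\big)=-a\mu+\Sigma,\qquad\Sigma=-ak\rho(v-v_\psi)|v|v .$$

Take cutoffs $0\le\chi_\alpha\le1$, equal to one for $|x-x_\alpha|\le2\Lambda r$ and supported in $|x-x_\alpha|<3\Lambda r$. Their supports are disjoint. Let $a^y,\psi^y$ be obtained by moving the jump at $x_\alpha$ to $y$, and set
$$\Phi_\alpha(t,y)=\int\chi_\alpha\, a^y\eta(u|\psi^y)(t)\,dx-\int_{t_0}^t\!\!\int\big(\chi_\alpha'\,a\,q(u;\psi)+\chi_\alpha\Sigma\big)\,dx\,dt' .$$
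Test the energy balance on $I(t)$ with $1-\sum\chi_\alpha$. The boundary terms have a good sign by (3). If the fronts move to $y_\alpha$ and the states stay frozen, the change of $E$ is therefore at most
$$\sum_\alpha\big(\Phi_\alpha(t_0+r,y_\alpha)-\Phi_\alpha(t_0,x_\alpha)\big)+\iint\Sigma. \tag{19}$$

Replacing a front by the nearby exact wave changes its relative energy by an affine function of $u$, with coefficients $O(\tau|s_\alpha|)$. This changes the corresponding term of (19) by $O(r\tau|s_\alpha|+r^2)$. So we may treat the fronts as exact waves.

*Shocks.* Divide $\Phi_\alpha$ by the smaller of the two weights. The result satisfies (9), or its reflection, up to an error $O(r)$ from the source. After rescaling to $\Omega$, the friction coefficient is $kr$. Corollary 11 gives a speed $\beta_\alpha$ such that the term in (19) is at most
$$-c\,r|s_\alpha|(\beta_\alpha-\sigma_\alpha)^2+r\,\varpi(d),$$
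where $\varpi(d)\to0$ as $d\to0$, uniformly over all fronts.

*Rarefactions.* The weight does not jump at a rarefaction. Let $u_L,u_R$ be its states, $i$ its family, and $\lambda=\lambda_i(u_L)+O(s_\alpha+\tau)$ its speed. Put $j=\nabla\eta(u_R)-\nabla\eta(u_L)$. Then
$$(q_R-\lambda\eta_R)-(q_L-\lambda\eta_L)=-j\cdot\big(f(u)-f(u_L)-\lambda(u-u_L)\big)+O(s_\alpha^2).$$
Up to $O(s_\alpha^2)$, the vector $j$ is a left $i$-eigenvector of size $O(s_\alpha)$. So the part linear in $u-u_L$ is $O(s_\alpha(s_\alpha+\tau))$.

The nonlinear part is nonpositive. Indeed, the mass flux is linear, the momentum flux is convex, and the second component of $j$ is $v_R-v_L>0$. The term in (19) is thus at most $Crs_\alpha(\varepsilon+\tau)+Cr^2$.

*Friction.* With $a$ and $\psi$ frozen, put
$$Y(t)=\int_{I(t)}ak|v_\psi|v_\psi\,(m-\rho v_\psi)\,dx .$$
This function is Lipschitz, because $u$ is a bounded weak solution and $a,\psi$ have bounded variation. Since $v\mapsto|v|v$ is increasing, $\int\Sigma\,dx\le-Y(t)$. Updating the states of $\psi$ by $\mathcal F_r$ changes $E$ by $rY(t_0+r)+O(r^2)$. The two friction contributions therefore add up to at most $O(r^2)$.

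Now sum over all steps and events. With
$$\mathcal D=\sum_{\text{steps}}\ \sum_{\text{shocks}}r|s_\alpha|(\beta_\alpha-\sigma_\alpha)^2,$$
we obtain
$$E(t_1)+c\,\mathcal D\le C\|u_0-U_0\|^2_{L^2(I(0))}+o(1). \tag{20}$$

### 5.4 Comparison with the BV solution

Apply (2) to $\psi$. During a transport step, the states of $\psi$ follow the friction equation. By (BV), the integrand in (2) is therefore at most
$$C\sum_{\text{shocks}}|s_\alpha||\beta_\alpha-\sigma_\alpha|+C(\varepsilon+\tau)+CN\varepsilon_1 .$$
The Cauchy–Schwarz inequality and $V\le C\delta$ give
$$\|\psi(t_1)-U(t_1)\|_{L^1(\mathbb R)}\le C\sqrt{t_1\mathcal D}+o(1).$$
By (3),
$$\|u(t_1)-\psi(t_1)\|_{L^1(-R,R)}\le C\sqrt{R\,E(t_1)} .$$
Combining these two bounds with (20) proves Theorem 1. ∎

## 6. Proofs of the corollaries

### Uniqueness

Take $M=2\bar\rho^\theta$, so that $u_0\in\mathcal U_M$. Every entropy solution with this datum stays in $\mathcal U_M$. To see this, let $g$ be even and convex, and let it vanish exactly on $[-M,M]$. Then $\eta_g\ge0$ vanishes exactly on $\mathcal U_M$. Moreover $|q_g|\le C\eta_g$ on the range of the solution, and $\nabla\eta_g\cdot G\le0$. Integration over cones gives $\eta_g(u)=0$.

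Now apply Theorem 1 with $U_0=u_0$ on a large interval and $U_0=\bar u$ outside it. Every entropy solution with datum $u_0$ equals $U$ on the corresponding cone. This proves uniqueness and, for $k=0$, the identification with Glimm's solution. Existence follows from the next argument.

### The schemes

Let the mesh size be $h$. Fix the ratio $\Delta t/h$ so that $2\max(1,\theta)M\Delta t\le h$. Start from the cell averages of $u_0$. In each time step, solve the Riemann problems for $k=0$ exactly, average over cells, and apply $\mathcal F_{\Delta t}$. Fixed cells give the Godunov scheme. Cells shifted by $h/2$ at each step give the Lax–Friedrichs scheme in staggered form.

Let $u^h$ be the resulting function. All three operations preserve $\mathcal U_M$. For completeness we recall the argument of [DCL], which shows that limit points of $u^h$ exist and are entropy solutions.

Let $u^{n-}$ be the solution just before the averaging at time $t_n$, and let $u^n$ be its cell average. Then
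$$\partial_t\eta_g(u^h)+\partial_xq_g(u^h)=-\mu^h_g+\Sigma^h_g-\sum_n\delta_{t=t_n}\nabla\eta_g(u^n)\cdot(u^{n-}-u^n). \tag{21}$$
Here $\Sigma_g^h$ comes from the friction steps and is a locally bounded measure. The measure $\mu^h_g$ consists of the dissipation at shocks and of $\sum_n\delta_{t=t_n}\eta_g(u^{n-}|u^n)$. It is nonnegative for convex $g$. Hence it is dominated by $\|g''\|_\infty$ times the corresponding measure for the energy.

The last term in (21) has mean zero on each cell. Integrating the energy balance therefore bounds $\mu_g^h$ locally, uniformly in $h$. On $\mathcal U_M$ we have $\eta(u|u')\ge c|u-u'|^{\gamma_*}$, where $\gamma_*=\max(2,\gamma)$. By Hölder's inequality, the last term in (21), applied to a test function $\chi$, is at most
$$Ch^{\alpha-1+1/\gamma_*}\|\chi\|_{C^\alpha}.$$
This tends to zero for $\alpha<1$ close to one.

So (21) is precompact in $W^{-1,r}_{\rm loc}$ for some $r>1$. It is also bounded in $W^{-1,\infty}$, and hence precompact in $H^{-1}_{\rm loc}$. By (CC), $u^h$ is precompact in $L^1_{\rm loc}$.

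By the CFL condition, $u^h$ equals the cell value on at least half of each space-time cell. So along a convergent subsequence, the piecewise constant interpolant has the same strong limit $u$, and $\Sigma_g^h\to\nabla\eta_g(u)\cdot G(u)$. Passing to the limit in (21) shows that $u$ is an entropy solution with datum $u_0$.

There is only one such solution, so the whole family converges. This proves Corollaries 2 and 3. ∎
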